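\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Cset}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sub}{\mathbb{S}}
\newcommand{\mc}{\mathcal}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Serre Prime Ideals and Reddening Sequences]
{Serre Prime Ideals, Total Positivity and the Existence of Reddening Sequences}
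\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dichotomy for all skew-symmetrizable cluster algebras. Either there is a reddening sequence, or there is a nontrivial monomial valuation which is zero on the frozen variables and nonnegative on all cluster variables. Such a valuation gives a Serre completely prime ideal of every monoidal categorification, a completely prime ideal of every quantization, and a boundary point of the totally positive part. In particular, a reddening sequence exists if and only if the $g$-vectors do not lie in a half-space, and if and only if the totally positive part is closed once the frozen variables are inverted. As applications, we show that every locally acyclic cluster algebra has a reddening sequence, and so does every finitely generated cluster algebra which equals its upper cluster algebra and has rational singularities.
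\end{abstract}
\maketitle

\section{Introduction}

\subsection{Serre prime ideals and totally positive parts}
Vashaw and Yakimov \cite{VY} attached a spectrum of {\em Serre prime ideals} to an abelian monoidal category, and to a ring with a positive basis. Their main examples are the categories $\mc{C}_w$ of modules over quiver Hecke algebras, which categorify cluster algebras \cite{KKKO}. They constructed Serre prime ideals of $\mc{C}_w$ whose quotients categorify closures of open Richardson varieties. In \cite[\S 1.3]{VY} they proposed that such spectra should explain the parallel between prime ideals of quantum algebras and totally positive cells, which had been established for matrices in \cite{GLL}.

In these examples the nonzero prime ideals in question, and the cells in the boundary of the totally positive part, all arise from the vanishing of frozen variables. For a general cluster algebra, the first question is therefore whether they can arise in any other way. We answer it completely: they can if and only if the cluster algebra has no {\em reddening sequence}. Read in the other direction, this is a general existence theorem for reddening sequences.

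\subsection{Reddening sequences}
A reddening, or green-to-red, sequence is a sequence of mutations after which all $c$-vectors are negative. These sequences go back to Keller \cite{Ke}; see \cite{DK} for a survey. Their existence is the standing hypothesis in much of the theory. It gives product formulas for Donaldson--Thomas invariants \cite{Ke}, the full Fock--Goncharov conjecture \cite{GHKK}, and Qin's description of the good bases of upper cluster algebras \cite{Q}. Muller proved that it is invariant under mutation and is inherited by full subquivers \cite{Mu2}.

Reddening sequences have been constructed family by family, for example for triangular extensions \cite{CL}, Banff quivers \cite{BM}, braid varieties \cite{CGGLSS}, and CGL extensions \cite{Ya}. Their nonexistence has been proved for mutation-cyclic matrices of rank 3 \cite{Se} and for once-punctured closed surfaces \cite{La}, where a linear inequality is preserved by all mutations; see also \cite{Yu}. To our knowledge, no necessary and sufficient condition was known in general. In particular, it was an open question whether every locally acyclic cluster algebra has a reddening sequence; see \cite{Mu2,Mi,BM} for this question and the evidence for it.

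\subsection{A criterion for the existence of reddening sequences}
Let $\mc{A}$ be a cluster algebra of geometric type with a skew-symmetrizable $n\times n$ exchange matrix $B$. Let $\mc{A}^\circ$ be its localization at the frozen variables. Vectors $\nu\in\Rset^n$ are mutated by the tropical exchange relation
\begin{equation}\label{trop}
\nu_k+\nu_k'=\min\Big(\sum_i [b_{ik}]_+\nu_i,\ \sum_i[-b_{ik}]_+\nu_i\Big),\qquad \nu_i'=\nu_i \ \text{ for } i\neq k,
\end{equation}
where $[a]_+:=\max(a,0)$.

\begin{maintheorem}
The following are equivalent:
\begin{enumerate}
\item[(r1)] $B$ has a reddening sequence;
\item[(r2)] The $g$-vectors of the cluster variables do not all lie in one closed half-space of $\Rset^n$ bounded by a linear hyperplane;
\item[(r3)] The only vector in $\Rset^n_{\geq0}$ which stays in $\Rset^n_{\geq 0}$ under all sequences of mutations \eqref{trop} is $0$;
\item[(r4)] The totally positive part is closed in the space of real points of $\mc{A}^\circ$.
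\end{enumerate}
If $R$ is a pointed cluster $\Zset_+$-ring for $\mc{A}$, they are also equivalent to:
\begin{enumerate}
\item[(r5)] Every nonzero Serre prime ideal of $R$ contains a frozen variable.
\end{enumerate}
\end{maintheorem}

The rings in (r5) are defined in \S\ref{rings}. The theta basis provides one for every $B$, and the Grothendieck rings of the categories $\mc{C}_w$ are further examples.

The substance of the theorem is the implication (r3) $\Rightarrow$ (r1). It produces a sequence of mutations from the absence of a valuation. Theorem \ref{finite} gives an effective form of it: if finitely many seeds suffice to verify (r3), then there is a reddening sequence whose $c$-vectors lie in an explicit finite set.

\subsection{Applications}
Gross, Hacking, Keel and Kontsevich say that the cluster complex is {\em large} if (r2) holds for some seed. They use this as a weakening of the existence of a maximal green sequence \cite[Proposition 0.14]{GHKK}. By the Main Theorem, it is equivalent to the existence of a reddening sequence. In Sections \ref{sec5} and \ref{sec6} we prove further that:
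\begin{enumerate}
\item Every locally acyclic cluster algebra has a reddening sequence.
\item If $\mc{A}^\circ$ is finitely generated, equals its upper cluster algebra, and has rational singularities (for example, is smooth), then $B$ has a reddening sequence.
\item If the cluster algebra with principal coefficients equals its upper cluster algebra, then the full Fock--Goncharov conjecture for it is equivalent to the existence of a reddening sequence.
\item If $B$ has no reddening sequence, then every monoidal categorification of $\mc{A}$ has a nonzero Serre completely prime ideal which contains no frozen object.
\end{enumerate}

\subsection{The method}
We select a finite set of chambers of the $g$-vector fan, make each of them half-open, and add their indicator functions. The resulting function $\phi$ takes the value $1$ at the origin. Its value at $(-1,\dots,-1)$ is $0$ unless one of the chambers is the negative orthant. An index formula then shows that $\phi$ has a singular point of the form $(\Theta\nu,\nu)$, where $\Theta$ is the skew-symmetric matrix attached to $B$. Singular points of this form are preserved by mutation, and the covector $\nu$ mutates by \eqref{trop}. All singular covectors of $\phi$ are nonnegative, so $\nu$ violates (r3).

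Our multiplicities are a polyhedral version of Kashiwara's characteristic cycle, and the index formula is modeled on his index theorem \cite[Ch.~IX]{KS}. The equation $\theta=\Theta\nu$ is the self-stability condition that appears in Bridgeland's work on scattering diagrams \cite{Br}. The study of reddening sequences through the chamber structure is due to \cite{GHKK,Mu2}. We use none of these theories beyond the facts collected in Theorem \ref{facts}.

\section{Cluster algebras and $g$-vector fans}\label{sec2}
This section fixes notation and recalls the properties of $g$-vectors that will be used.

\subsection{Seeds}
Denote $\Zset_+:=\{0,1,\dots\}$. Let $e_1,\dots,e_n$ be the standard basis of $\Rset^n$, $\langle\cdot,\cdot\rangle$ the standard inner product, and $\one:=e_1+\dots+e_n$.

Let $\widetilde{B}=(b_{ik})$ be an integer $m\times n$ matrix, $m\geq n$. Assume that its top $n\times n$ block $B$ is skew-symmetrizable, i.e., $DB$ is skew-symmetric for some $D=\mathrm{diag}(d_1,\dots,d_n)$ with $d_i>0$. Let $\TT_n$ be the $n$-regular tree with edges labeled by $1,\dots,n$ and with root $t_0$. Mutation attaches to each $t\in\TT_n$ a matrix $B_t=(b_{ij;t})$ and cluster variables $x_{1;t},\dots,x_{n;t}$. We write $x_i:=x_{i;t_0}$, and $x_{n+1},\dots,x_m$ for the frozen variables, which we also count as cluster variables.

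The cluster variables generate the ring $\mc{A}\subseteq\Zset[x_1^{\pm1},\dots,x_m^{\pm1}]$. Set
\[
\mc{A}^\circ:=\mc{A}[x_{n+1}^{-1},\dots,x_m^{-1}],\qquad \hat y_k:=\prod_{i=1}^m x_i^{b_{ik}},\qquad \Theta_t:=B_tD^{-1},\qquad\Theta:=\Theta_{t_0}.
\]
The matrices $\Theta_t$ are skew-symmetric.

Consider an edge of $\TT_n$ with label $k$ joining $s$ and $s'$. For a sign $\ep$, define the matrix $E_\ep=E^s_{k,\ep}$ by
\[
E_\ep e_i=e_i\ \text{ for } i\neq k,\qquad E_\ep e_k=-e_k+\sum_{i=1}^n[\ep b_{ik;s}]_+e_i.
\]
The matrix mutation rule gives, for both signs,
\begin{equation}\label{E}
E_\ep^2=1,\qquad \Theta_{s'}=E_\ep\Theta_sE_\ep^T.
\end{equation}
Define the piecewise linear bijection $\eta^s_k$ of $\Rset^n$ by
\[
\eta^s_k(\theta):=E_\ep\theta\quad\text{if}\quad \ep\theta_k\geq0.
\]
Its inverse is $\eta^{s'}_k$.

\subsection{Chambers}
For $s,t\in\TT_n$, let $g^s_{j;t}\in\Zset^n$ be the $g$-vector of $x_{j;t}$ with respect to the seed at $s$. The superscript is omitted when $s=t_0$.

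The next theorem rests on the sign-coherence, positivity and fan theorems of \cite[Theorems 2.13, 4.10, 5.11 and Corollary 5.5]{GHKK}. The formulas in it are from \cite{FZ,NZ}.

\begin{theorem}\label{facts}
\begin{enumerate}
\item We have $x_{j;t}=p\,x^{g_{j;t}}F(\hat y_1,\dots,\hat y_n)$, where $p$ is a Laurent monomial in the frozen variables and $F$ is a polynomial with nonnegative coefficients and constant term $1$.
\item The vectors $g^s_{1;t},\dots,g^s_{n;t}$ form a basis of $\Zset^n$. Each vector of the dual basis $c^s_{1;t},\dots,c^s_{n;t}$ is either {\em positive} or {\em negative}, i.e., lies in $\Zset_+^n$ or in $-\Zset_+^n$.
\item Let $t$ and $t'$ be joined by an edge with label $k$, and let $\ep$ be the sign of $c^s_{k;t}$. Then $c^s_{k;t'}=-c^s_{k;t}$, and for $j\neq k$,
\[
g^s_{j;t'}=g^s_{j;t},\qquad c^s_{j;t'}=c^s_{j;t}+[-\ep b_{jk;t}]_+c^s_{k;t}.
\]
\item Let $C^s_t$ be the cone spanned by $g^s_{1;t},\dots,g^s_{n;t}$. Each of these cones lies in a closed orthant. For fixed $s$, any two of them are equal or have disjoint interiors.
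\item If $s$ and $s'$ are joined by an edge with label $k$, then $g^{s'}_{j;t}=\eta^s_k(g^s_{j;t})$.
\end{enumerate}
\end{theorem}

The cones $C^s_t$ will be called {\em chambers}. The vectors $c^s_{j;t}$ are the primitive inner normals to their facets. By parts (4) and (5), $\eta^s_k$ maps $C^s_t$ linearly onto $C^{s'}_t$. Part (3) and \eqref{E} give, by induction,
\begin{equation}\label{bcc}
b_{ij;t}=d_j\langle c_{i;t},\Theta c_{j;t}\rangle.
\end{equation}

The vectors $c_{j;t}$ are the $c$-vectors of the matrix $-B^T=DBD^{-1}$, and they have the same signs as those of $B$. So a {\em reddening sequence} is a path from $t_0$ to a vertex $t$ for which all $c_{j;t}$ are negative. In this case $C_t$ contains the negative orthant, and therefore equals it by part (4). In particular, $-e_1,\dots,-e_n$ are $g$-vectors.

\subsection{Nonnegative tropical points}
For $\nu\in\Rset^n$, define $\nu^t\in\Rset^n$ by setting $\nu^{t_0}:=\nu$ and applying \eqref{trop} along the edges of $\TT_n$. The map $\nu\mapsto\nu^t$ is a positively homogeneous homeomorphism.

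\begin{definition}
The set of {\em nonnegative tropical points} of $B$ is
\[
\mc{V}(B):=\{\nu\in\Rset^n\mid \nu^t\in\Rset^n_{\geq0}\ \text{ for all } t\in\TT_n\}.
\]
\end{definition}

Condition (r3) says that $\mc{V}(B)=\{0\}$. For a nonzero Laurent polynomial $f$ in $x_1,\dots,x_m$, let $\val_\nu(f)$ be the minimum of $\sum_{i\leq n}a_i\nu_i$ over the monomials $x^a$ of $f$. This is a valuation, and it is zero on the frozen variables. By Theorem \ref{facts}(1), no cancellation occurs in the exchange relations. Hence
\begin{equation}\label{val}
\val_\nu(x_{j;t})=\nu^t_j\leq\langle g_{j;t},\nu\rangle.
\end{equation}
Thus $\nu\in\mc{V}(B)$ if and only if $\val_\nu\geq0$ on $\mc{A}^\circ\otimes\Cset$.

The next lemma relates the mutation of $\nu$ to the mutation of $g$-vectors.

\begin{lemma}\label{pair}
Let $s$ and $s'$ be joined by an edge with label $k$. Let $\nu\in\Rset^n$ and $\theta:=\Theta_s\nu^s$. For every sign $\ep$ with $\ep\theta_k\geq0$, we have
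\[
\nu^{s'}=E_\ep^T\nu^s\qquad\text{and}\qquad\eta^s_k(\theta)=\Theta_{s'}\nu^{s'}.
\]
\end{lemma}
\begin{proof}
Since $\Theta_s$ is skew-symmetric, $\theta_k=-d_k^{-1}\sum_ib_{ik;s}\nu^s_i$. So the inequality $\ep\theta_k\geq0$ says that the minimum in \eqref{trop} equals $\sum_i[\ep b_{ik;s}]_+\nu^s_i$. This is the first identity. The second follows from the first and \eqref{E}.
\end{proof}

\section{Singular points of constructible functions}\label{sec3}
In this section we define the singular points of a piecewise constant function on $\Rset^n$. We prove that singular points of the form $(\Theta\alpha,\alpha)$ exist under a simple condition, and that they are preserved by mutation.

\subsection{Multiplicities}
A {\em cone} will mean a closed convex polyhedral cone in $\Rset^n$ with apex $0$. The dual of a cone $\sigma$ is
\[
\sigma^\vee:=\{\alpha\in\Rset^n\mid\langle u,\alpha\rangle\geq0\text{ for all }u\in\sigma\}.
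\]
Let $\CF$ be the group of functions $\Rset^n\to\Zset$ generated by the indicator functions $1_\sigma$ of cones. The {\em germ} of $\phi\in\CF$ at $\theta\in\Rset^n$ is the function
\[
\phi_\theta(u):=\lim_{\delta\to0^+}\phi(\theta+\delta u).
\]
The germ of $1_\sigma$ at $\theta$ is $1_{\sigma+\Rset\theta}$ if $\theta\in\sigma$, and is $0$ otherwise. Therefore $\phi_\theta\in\CF$, and $\phi(\theta+u)=\phi_\theta(u)$ for all small $u$.

There is a linear functional $\chi$ on the span of the indicator functions of closed convex polyhedra which takes the value $1$ on every nonempty polyhedron \cite[Theorem I.7.4]{Ba}. For $\theta,\alpha\in\Rset^n$ define the {\em multiplicity}
\[
m_\phi(\theta,\alpha):=\phi_\theta(0)-\chi\big(\phi_\theta\cdot 1_{\{u\,\mid\,\langle u,\alpha\rangle=-1\}}\big).
\]
It is additive in $\phi$ and depends only on $\phi_\theta$ and $\alpha$. Since $(\sigma+\Rset\theta)^\vee=\sigma^\vee\cap\theta^\perp$, we have
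\begin{equation}\label{mcone}
m_{1_\sigma}(\theta,\alpha)=
\begin{cases}
1,&\text{if } \theta\in\sigma,\ \alpha\in\sigma^\vee\text{ and }\langle\theta,\alpha\rangle=0,\\
0,&\text{otherwise.}
\end{cases}
\end{equation}
It follows that $m_\phi(\theta,0)=\phi(\theta)$, that $m_\phi$ is invariant under positive rescaling, and that $m_\phi(\theta,\alpha)=0$ unless $\langle\theta,\alpha\rangle=0$.

\begin{definition}
Let $\phi\in\CF$.

(1) A pair $(\theta,\alpha)$ is {\em regular} for $\phi$ if $\phi_\theta$ is an integer combination of functions $1_\sigma$ with $\alpha\notin\sigma^\vee$. Otherwise it is {\em singular}.

(2) The function $\phi$ is {\em oriented} if it is an integer combination of functions $1_\sigma$ with $\sigma^\vee\subseteq\Rset^n_{\geq0}$.
\end{definition}

\begin{lemma}\label{reg}
\begin{enumerate}
\item If $(\theta,\alpha)$ is regular for $\phi$, then $m_\phi$ vanishes in a neighborhood of $(\theta,\alpha)$.
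\item If $\phi$ is oriented and $(\theta,\alpha)$ is singular for $\phi$, then $\alpha\in\Rset^n_{\geq0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $\phi_\theta=\sum n_\sigma1_\sigma$ with $\alpha\notin\sigma^\vee$. For small $u$, the germ of $\phi$ at $\theta+u$ is the germ of $\phi_\theta$ at $u$. Hence $m_\phi(\theta+u,\beta)=\sum n_\sigma m_{1_\sigma}(u,\beta)$. The cones $\sigma^\vee$ are closed, so by \eqref{mcone} this sum vanishes for $\beta$ close to $\alpha$.

(2) Since $(\sigma+\Rset\theta)^\vee\subseteq\sigma^\vee$, the germ $\phi_\theta$ is oriented. So every pair $(\theta,\alpha)$ with $\alpha\notin\Rset^n_{\geq0}$ is regular.
\end{proof}

\subsection{An index formula}
\begin{proposition}\label{index}
Let $M$ be a real $n\times n$ matrix with $\langle M\alpha,\alpha\rangle>0$ for all $\alpha\neq0$. For all $\phi\in\CF$ and $\xi\in\Rset^n$,
\[
\sum_{\alpha\in\Rset^n}m_\phi(M\alpha+\xi,\alpha)=\phi(0),
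\]
and the sum has finitely many nonzero terms.
\end{proposition}
\begin{proof}
By additivity we may take $\phi=1_\sigma$. By \eqref{mcone}, we have to show that there is exactly one $\alpha\in\sigma^\vee$ such that $M\alpha+\xi\in\sigma$ and $\langle M\alpha+\xi,\alpha\rangle=0$. This is a case of Stampacchia's theorem on variational inequalities \cite[Ch.~II]{KiSt}; we recall the argument.

As $\sigma=\sigma^{\vee\vee}$, the two conditions on $\alpha\in\sigma^\vee$ are equivalent to
\[
\langle M\alpha+\xi,\beta-\alpha\rangle\geq0\quad\text{for all }\beta\in\sigma^\vee.
\]
For any $\rho>0$, this says that $\alpha$ is a fixed point of the map $\alpha\mapsto\pi(\alpha-\rho(M\alpha+\xi))$, where $\pi$ is the nearest point projection onto $\sigma^\vee$. The map $\pi$ does not increase distances, and $\|1-\rho M\|<1$ for small $\rho$. So there is a unique fixed point.
\end{proof}

\begin{theorem}\label{fixed}
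Let $\phi\in\CF$ be oriented, and assume that $\phi(0)\neq\phi(-\one)$. Then there is $\nu\neq0$ such that $(\Theta\nu,\nu)$ is singular for $\phi$.
\end{theorem}
\begin{proof}
Let $h>0$. Apply Proposition \ref{index} with $M:=\Theta+h$ and $\xi:=-\one$. The term with $\alpha=0$ is $\phi(-\one)$. Hence there is $\alpha\neq0$ such that
\[
m_\phi(\Theta\alpha+h\alpha-\one,\alpha)\neq0.
\]
By Lemma \ref{reg}, $\alpha\in\Rset^n_{\geq0}$. Put $a:=\langle\one,\alpha\rangle>0$. We have $\langle\Theta\alpha+h\alpha-\one,\alpha\rangle=0$, and $\Theta$ is skew-symmetric. Therefore
\[
a=h\langle\alpha,\alpha\rangle\leq ha^2,\qquad\text{so}\qquad a^{-1}\leq h.
\]
The vector $\nu_h:=\alpha/a$ lies in the standard simplex, and
\[
m_\phi(\Theta\nu_h+h\nu_h-a^{-1}\one,\ \nu_h)\neq0.
\]
Choose a sequence $h\to0$ along which $\nu_h$ converges to some $\nu$. Then $\nu\neq0$, and $(\Theta\nu,\nu)$ is a limit of points at which $m_\phi\neq0$. It is singular by Lemma \ref{reg}(1).
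\end{proof}

\subsection{Invariance under mutation}
\begin{proposition}\label{inv}
Let $s$ and $s'$ be joined by an edge with label $k$, and let $\phi,\phi'\in\CF$ satisfy $\phi'\circ\eta^s_k=\phi$. For all $\nu\in\Rset^n$, the pair $(\Theta_s\nu^s,\nu^s)$ is regular for $\phi$ if and only if $(\Theta_{s'}\nu^{s'},\nu^{s'})$ is regular for $\phi'$.
\end{proposition}
\begin{proof}
Denote $\eta:=\eta^s_k$, $\alpha:=\nu^s$, $\alpha':=\nu^{s'}$, $\theta:=\Theta_s\alpha$ and $\theta':=\Theta_{s'}\alpha'$. By Lemma \ref{pair} and \eqref{E}, we have $\theta'=\eta(\theta)$, and
\begin{equation}\label{same}
\langle E_\ep u,\alpha'\rangle=\langle u,\alpha\rangle\quad\text{for all $u$, whenever }\ep\theta_k\geq0.
\end{equation}
The roles of $s$ and $s'$ are symmetric, so it is enough to prove one implication. Assume that $\phi_\theta=\sum n_\sigma1_\sigma$, where each $\sigma$ contains a vector $u$ with $\langle u,\alpha\rangle<0$.

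Suppose that $\theta_k\neq0$. Then $\eta=E_\ep$ near $\theta$, where $\ep$ is the sign of $\theta_k$. So $\phi'_{\theta'}=\sum n_\sigma1_{E_\ep\sigma}$, and $\alpha'\notin(E_\ep\sigma)^\vee$ by \eqref{same}.

Suppose that $\theta_k=0$. Then $\eta(\theta+u)=\theta'+\eta(u)$ for all $u$, and so $\phi'_{\theta'}=\sum n_\sigma1_{\eta(\sigma)}$. Fix $\sigma$ and $u\in\sigma$ with $\langle u,\alpha\rangle<0$. Choose $\ep$ with $\ep u_k\geq0$, and set $\tau:=\{v\in\sigma\mid\ep v_k\geq0\}$. The map $\eta$ agrees with $E_\ep$ on $\tau$ and with $E_{-\ep}$ on $\sigma\setminus\tau$. Hence
\[
1_{\eta(\sigma)}=1_{E_\ep\tau}+1_{E_{-\ep}\sigma}-1_{E_{-\ep}\tau}.
\]
Each of the three cones on the right contains $E_+u$ or $E_-u$. Since $\theta_k=0$, \eqref{same} holds for both signs. So $\alpha'$ is not in the dual of any of these cones, and $(\theta',\alpha')$ is regular for $\phi'$.
\end{proof}

\section{Construction of reddening sequences}\label{sec4}
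In this section we prove that (r3) implies (r1). We construct one function on the $g$-vector fan which is oriented with respect to each of finitely many prescribed seeds, and apply to it the results of Section \ref{sec3}.

\subsection{A finiteness property of the $g$-vector fan}
Let $N\subset\Zset^n$ be a finite set with $N=-N$. A walk $u_0,\dots,u_\ell$ in $\TT_n$, with edge labels $k_1,\dots,k_\ell$, will be called an {\em $N$-walk} if $c_{k_i;u_{i-1}}\in N$ for all $i$. The reverse of an $N$-walk is an $N$-walk.

\begin{proposition}\label{walks}
There are only finitely many chambers $C_t$ for which $t$ is the endpoint of an $N$-walk starting at $t_0$.
\end{proposition}
\begin{proof}
Call a walk {\em simple} if the chambers $C_{u_0},\dots,C_{u_\ell}$ are distinct. By Theorem \ref{facts}(3) and (4), for each facet of a chamber there is exactly one other chamber with the same facet, and it is reached by one mutation. Thus a shortest $N$-walk from $t_0$ to a given chamber is simple. It suffices to bound the lengths of simple $N$-walks.

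By Theorem \ref{facts}(3) and \eqref{bcc}, there is a constant $\kappa\geq1$, depending only on $B$ and $N$, such that
\begin{equation}\label{grow}
\|c_{j;u'}\|\leq\kappa\|c_{j;u}\|\quad\text{for all $j$ and all consecutive vertices $u,u'$ of an $N$-walk.}
\end{equation}
We show by induction on $p$ that there is $L_p$ with the following property: every simple $N$-walk which uses at most $p$ different labels, and starts at any vertex, has length at most $L_p$. We may take $L_0=0$.

Consider such a walk of length $\ell>L_{p-1}$, and let $I$ be its set of labels. Every subwalk of length $L_{p-1}+1$ uses all labels in $I$. So for each vertex $u_i$ and each $j\in I$, there is a vertex $u$ of the walk, at most $L_{p-1}+1$ steps from $u_i$, with $c_{j;u}\in N$. By \eqref{grow},
\[
\|c_{j;u_i}\|\leq\kappa^{L_{p-1}+1}\max_{c\in N}\|c\|\quad\text{for all }j\in I\text{ and }0\leq i\leq\ell.
\]
Hence the number of possible tuples $(c_{j;u_i})_{j\in I}$ is bounded in terms of $B$, $N$ and $p$.

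These tuples are distinct for distinct $i$. Indeed, the vectors $g_{j;u_i}$ with $j\notin I$ do not depend on $i$. In a neighborhood of their sum, the chamber $C_{u_i}$ is defined by the inequalities $\langle\theta,c_{j;u_i}\rangle\geq0$ for $j\in I$. So two chambers with the same tuple have a common interior point, and thus coincide. This bounds $\ell$ and completes the induction.
\end{proof}

\subsection{Half-open chambers}
Fix a finite subtree $\Sub\subset\TT_n$ containing $t_0$. For $s\in\Sub$, let $t_0=s_0,s_1,\dots,s_r=s$ be the path from the root, with labels $k_1,\dots,k_r$. Let $\mc{E}_s$ be the set of the matrices
\[
E^{s_{r-1}}_{k_r,\ep_r}\cdots E^{s_0}_{k_1,\ep_1}
\]
for all choices of signs. Define the finite set
\[
N(\Sub):=\{\pm A^Te_k\mid s\in\Sub,\ A\in\mc{E}_s,\ 1\leq k\leq n\}.
\]
By Theorem \ref{facts}(4) and (5), for all $t\in\TT_n$ and $s\in\Sub$ there is $A\in\mc{E}_s$ such that $g^s_{j;t}=Ag_{j;t}$ for all $j$. Then $c_{j;t}=A^Tc^s_{j;t}$, and so
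\begin{equation}\label{shallow}
c^s_{j;t}=\pm e_k\quad\Rightarrow\quad c_{j;t}\in N(\Sub).
\end{equation}

For $s\in\Sub$, let $\Sigma^s$ be the set of chambers $C^s_t$, where $t$ runs over the endpoints of the $N(\Sub)$-walks starting at $t_0$. It is finite by Proposition \ref{walks}. By \eqref{shallow}, it has the following property:
\begin{enumerate}
\item[$(*)$] If $C\in\Sigma^s$ has a facet in a coordinate hyperplane, then the chamber on the other side of this facet belongs to $\Sigma^s$.
\end{enumerate}
For a chamber $C$ with primitive inner normals $c_1,\dots,c_n$, define the {\em half-open chamber}
\[
C^+:=\{\theta\mid\langle\theta,c_j\rangle\geq0\text{ for positive }c_j,\ \ \langle\theta,c_j\rangle>0\text{ for negative }c_j\}.
\]
Equivalently, $\theta\in C^+$ if and only if $\theta+\delta\one$ is an interior point of $C$ for all small $\delta>0$. In particular, the sets $C^+$ for $C\in\Sigma^s$ are disjoint. Set
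\[
\phi^s:=\sum_{C\in\Sigma^s}1_{C^+}.
\]

\begin{lemma}\label{phi}
\begin{enumerate}
\item The functions $\phi^s$ belong to $\CF$ and are oriented.
\item If $s,s'\in\Sub$ are joined by an edge with label $k$, then $\phi^{s'}\circ\eta^s_k=\phi^s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For a chamber $C$, let $|c_j|$ be the positive one of the vectors $\pm c_j$. Let $f_j$ be the indicator function of the half-space $\langle\theta,|c_j|\rangle\geq0$. Then
\[
1_{C^+}=\prod_{c_j\text{ positive}}f_j\ \prod_{c_j\text{ negative}}(1-f_j).
\]
After expanding, each term is, up to sign, the indicator function of a cone whose dual is spanned by some of the vectors $|c_j|$.

(2) Let $U^s$ be the union of the chambers in $\Sigma^s$, and let $w:=\one-e_k$. We claim that for every $\theta$ and all small $\delta>0$,
\begin{equation}\label{w}
\phi^s(\theta)=1_{U^s}(\theta+\delta w).
\end{equation}
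A normal $c_j\neq\pm e_k$ is primitive, and is either positive or negative. So $\langle w,c_j\rangle$ is nonzero and has the sign of $c_j$. Therefore, for $C\in\Sigma^s$, the conditions $\theta\in C^+$ and $\theta+\delta w\in C$ are equivalent, with one exception. The exception occurs when $\theta_k=0$ and $-e_k$ is an inner normal of $C$, and in that case $\theta\notin C^+$.

This shows that $\phi^s(\theta)=1$ implies $\theta+\delta w\in U^s$. Conversely, let $\theta+\delta w\in C\in\Sigma^s$. If the exception does not occur, then $\theta\in C^+$. If it does, then $\theta+\delta w$ lies in the facet of $C$ with normal $-e_k$. The chamber $C'$ on the other side of this facet belongs to $\Sigma^s$ by $(*)$. It contains $\theta+\delta w$ and has the inner normal $e_k$, so $\theta\in(C')^+$. This proves \eqref{w}.

The identity \eqref{w} also holds for $s'$, with the same vector $w$. We have $\eta^s_k(U^s)=U^{s'}$, and $\eta^s_k(\theta+\delta w)=\eta^s_k(\theta)+\delta w$ because $w_k=0$. Part (2) follows.
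\end{proof}

\subsection{The existence theorem}
\begin{theorem}\label{finite}
Let $\Sub\subset\TT_n$ be a finite subtree containing $t_0$. At least one of the following holds:
\begin{enumerate}
\item Some $N(\Sub)$-walk starting at $t_0$ ends at a vertex $t$ for which all $c_{j;t}$ are negative;
\item There is $\nu\neq0$ such that $\nu^s\in\Rset^n_{\geq0}$ for all $s\in\Sub$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume that (1) fails. The positive orthant belongs to $\Sigma^{t_0}$, so $\phi^{t_0}(0)=1$. A half-open chamber contains $-\one$ only if all of its normals are negative, so $\phi^{t_0}(-\one)=0$.

By Lemma \ref{phi}(1) and Theorem \ref{fixed}, there is $\nu\neq0$ such that $(\Theta\nu,\nu)$ is singular for $\phi^{t_0}$. Apply Lemma \ref{phi}(2) and Proposition \ref{inv} along the edges of $\Sub$. We obtain that $(\Theta_s\nu^s,\nu^s)$ is singular for $\phi^s$ for every $s\in\Sub$. Since $\phi^s$ is oriented, Lemma \ref{reg}(2) gives $\nu^s\in\Rset^n_{\geq0}$.
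\end{proof}

\begin{theorem}\label{main1}
The conditions {\rm(r1)}, {\rm(r2)} and {\rm(r3)} are equivalent.
\end{theorem}
\begin{proof}
(r1) $\Rightarrow$ (r2): All vectors $\pm e_i$ are $g$-vectors.

(r2) $\Rightarrow$ (r3): If $\nu\in\mc{V}(B)$, then $\langle g_{j;t},\nu\rangle\geq0$ for all $j$ and $t$ by \eqref{val}. So $\nu=0$.

(r3) $\Rightarrow$ (r1): Let $\Delta$ be the standard simplex in $\Rset^n$. The closed sets $\{\nu\in\Delta\mid\nu^t\in\Rset^n_{\geq0}\}$ for $t\in\TT_n$ have empty intersection. By compactness, this is already so for the vertices $t$ of some finite subtree $\Sub$ containing $t_0$. For this subtree the second alternative of Theorem \ref{finite} fails, so the first one holds.
\end{proof}

\begin{example}
For the Markov matrix
\[
B=\begin{pmatrix}0&2&-2\\-2&0&2\\2&-2&0\end{pmatrix},
\]
the vector $\one$ is fixed by all mutations. It defines a grading in which all cluster variables have degree $1$.

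Gradings do not suffice in general. Add a fourth index with $b_{41}=-b_{14}=1$ and no other new nonzero entries. The resulting matrix is invertible, so the coefficient-free cluster algebra has no nontrivial grading with homogeneous cluster variables. The matrix has no reddening sequence, because it contains the Markov matrix \cite{Mu2}. By Theorem \ref{main1}, it has a nonzero nonnegative tropical point.
\end{example}

\section{Serre prime ideals and the totally positive part}\label{sec5}
In this section we attach prime ideals and boundary points to the elements of $\mc{V}(B)$, and complete the proof of the Main Theorem.

\subsection{Cluster $\Zset_+$-rings}\label{rings}
We use the terminology of \cite[\S 6]{VY}. A {\em $\Zset_+$-ring} is a ring $R$ with a $\Zset$-basis $\BB$ whose structure constants are nonnegative. A {\em Serre ideal} is an ideal spanned by a subset of $\BB$. A proper Serre ideal $P$ is {\em Serre completely prime} if for $b,b'\in\BB$, $bb'\in P$ implies that $b\in P$ or $b'\in P$. For commutative $R$ this is the same as being {\em Serre prime} \cite[Theorem 6.10]{VY}.

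\begin{definition}
A {\em cluster $\Zset_+$-ring} for $\mc{A}$ is a $\Zset_+$-ring $R$ with $\mc{A}\subseteq R\subseteq\Zset[x_1^{\pm1},\dots,x_m^{\pm1}]$ such that
\begin{enumerate}
\item the cluster monomials belong to $\BB$, and
\item every $b\in\BB$ occurs in the expansion of some product of cluster variables.
\end{enumerate}
It is {\em pointed} if, in addition, $\widetilde{B}$ has rank $n$ and every $b\in\BB$ has the form $x^{g(b)}F_b(\hat y)$, where $F_b$ is a polynomial with constant term $1$ and the vectors $g(b)\in\Zset^m$ are distinct.
\end{definition}

Every $b\in\BB$ is a Laurent polynomial with nonnegative coefficients. Indeed, for a suitable $a\in\Zset_+^m$ the product $x^ab$ is a polynomial, and its expansion into monomials is its expansion in $\BB$.

\begin{example}
(1) A {\em monoidal categorification} of $\mc{A}$ \cite{HL} is an abelian monoidal category $\mc{C}$, with biexact tensor product and objects of finite length, such that $K_0(\mc{C})\cong\mc{A}$ and the cluster monomials are classes of simple objects. Then $K_0(\mc{C})$ is a cluster $\Zset_+$-ring. For the categories $\mc{C}_w$, with the grading forgotten, it is pointed \cite{KKKO,KK}.

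(2) Take any $B$ with principal coefficients. By \cite[Theorem 0.3]{GHKK}, the theta functions which occur in products of cluster variables span a pointed cluster $\Zset_+$-ring.
\end{example}

\subsection{The ideals and points attached to a nonnegative tropical point}
Let $X(\Rset)$ be the set of ring homomorphisms $\mc{A}^\circ\to\Rset$, with the topology of pointwise convergence. Its {\em totally positive part} $X_{>0}$ consists of the homomorphisms which are positive on all cluster variables. By Theorem \ref{facts}(1), these are exactly the evaluations at points of $\Rset_{>0}^m$.

\begin{proposition}\label{three}
Let $0\neq\nu\in\mc{V}(B)$. Let $Z_\nu$ be the set of the cluster variables $x_{j;t}$ with $\nu^t_j>0$. It is nonempty and contains no frozen variable.
\begin{enumerate}
\item There is a point $z_\nu$ in the closure of $X_{>0}$ such that the cluster variables vanishing at $z_\nu$ are those in $Z_\nu$.
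\item For every cluster $\Zset_+$-ring $R$, the elements $b\in\BB$ with $\val_\nu(b)>0$ span a Serre completely prime ideal $P_\nu$. The cluster variables in $P_\nu$ are those in $Z_\nu$.
\item Every quantum cluster algebra $\mc{A}_q$ with matrix $\widetilde{B}$, in the sense of \cite{BZ}, has a completely prime ideal such that the quantum cluster variables in it are those which specialize to elements of $Z_\nu$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Evaluate at $(h^{\nu_1},\dots,h^{\nu_n},1,\dots,1)$ and let $h\to0^+$. Since $\val_\nu\geq0$ on $\mc{A}^\circ$, these points converge to a point $z_\nu\in X(\Rset)$. A Laurent polynomial in $\mc{A}^\circ$ with nonnegative coefficients vanishes at $z_\nu$ if and only if its valuation is positive. Now use \eqref{val}.

(2) The elements of $\BB$ have nonnegative Laurent coefficients. So the valuation of a nonnegative combination of them is the minimum of the valuations of its terms. Applying this to products of cluster variables shows that $\val_\nu(b)\geq0$ for all $b\in\BB$. Applying it to $bb'$, for $b,b'\in\BB$, shows that
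\[
bb'\in P_\nu\quad\Longleftrightarrow\quad\val_\nu(b)+\val_\nu(b')>0.
\]
Hence $P_\nu$ is an ideal. It does not contain $1$, and it is Serre completely prime. The last assertion follows from \eqref{val}.

(3) The algebra $\mc{A}_q$ lies in the initial quantum torus \cite{BZ}. The definition of $\val_\nu$ makes sense on this torus and gives a valuation. We check by induction along $\TT_n$ that the quantum cluster variable $X_{j;t}$ has valuation $\nu^t_j$. The quantum exchange relation gives $\val_\nu(X_{j;t})\geq\nu^t_j$. The opposite inequality holds because $X_{j;t}$ specializes to $x_{j;t}$. Therefore $\val_\nu\geq0$ on $\mc{A}_q$, and the elements of positive valuation, together with $0$, form the required ideal.
\end{proof}

Note that $P_\nu$ is spanned by the basis elements which vanish at the limit point in part (1).

\subsection{Proof of the Main Theorem}
By Proposition \ref{three}(1) and (2), each of (r4) and (r5) implies (r3). In view of Theorem \ref{main1}, it remains to show that (r1) implies both of them.

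Assume (r1). For $1\leq i\leq n$, let $x_i^*$ be a cluster variable with $g$-vector $-e_i$. By Theorem \ref{facts}(1),
\begin{equation}\label{dual}
x_ix_i^*=p_iF_i(\hat y),
\end{equation}
where $p_i$ is a Laurent monomial in the frozen variables, and $F_i$ has nonnegative coefficients and constant term $1$.

To prove (r4), consider the closed subset of $X(\Rset)$ defined by
\[
z(x_i)\geq0\quad(1\leq i\leq m),\qquad z(x_ix_i^*)\geq z(p_i)\quad(1\leq i\leq n).
\]
It contains $X_{>0}$ by \eqref{dual}. At any point $z$ of it the frozen variables are positive, since they are invertible. So $z(p_i)>0$, and then $z(x_i)>0$ for all $i$. Thus this closed set equals $X_{>0}$.

To prove (r5), let $P$ be a nonzero Serre prime ideal of $R$. Multiplying a basis element in $P$ by a suitable monomial, we get a nonzero polynomial in $P$. Hence $P$ contains a monomial $x^a$ with $a\in\Zset_+^m$. Multiply it by $\prod_{i\leq n}(x_i^*)^{a_i}$ and by a large power of $x_{n+1}\cdots x_m$. By \eqref{dual}, we obtain an element
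\[
f=p\,F(\hat y)\in P,
\]
where $p$ is a monomial in the frozen variables and $F$ has constant term $1$. The element $f$ is a nonnegative combination of basis elements, all of which lie in $P$.

One of these, say $b$, contains the Laurent monomial $p$. So $p=x^{g(b)}\hat y^v$ for some $v\in\Zset_+^n$. Also $x^{g(b)}$ is a monomial of $f$, so $x^{g(b)}=p\,\hat y^{v'}$ for some $v'\in\Zset_+^n$. As $\widetilde{B}$ has rank $n$, we get $v=v'=0$. Thus $g(b)=g(p)$, and so $p=b\in P$. Since $P$ is Serre prime, it contains a frozen variable. \qed

\subsection{Monoidal categorifications}
For a monoidal categorification $\mc{C}$, the map $K_0$ is a bijection between the Serre completely prime ideals of $\mc{C}$ and those of $K_0(\mc{C})$ \cite[Theorem 6.12]{VY}. Theorem \ref{main1} and Proposition \ref{three}(2) give the following.

\begin{corollary}
Let $\mc{C}$ be a monoidal categorification of $\mc{A}$. If $B$ has no reddening sequence, then $\mc{C}$ has a nonzero Serre completely prime ideal which contains no frozen object.

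In particular, assume that for every simple object $L$ of $\mc{C}$ there is an object $L'$ such that some product of frozen objects is a composition factor of $L\otimes L'$. Then $B$ has a reddening sequence.
\end{corollary}

The assumption in the second statement is the form that the existence of duals takes before the frozen objects are inverted.

\section{Local acyclicity, singularities and duality}\label{sec6}
In this section we derive the remaining applications. Each of them rules out nonzero elements of $\mc{V}(B)$ by a property of the algebra $\mc{A}^\circ_\Cset:=\mc{A}^\circ\otimes\Cset$. The {\em upper cluster algebra} $\mc{U}$ is the intersection of the complex Laurent polynomial rings of all seeds, with the frozen variables inverted.

\subsection{A local-to-global principle}
For $t\in\TT_n$ and $I\subseteq\{1,\dots,n\}$, set $x_{I;t}:=\prod_{i\in I}x_{i;t}$. Let $B_t\setminus I$ be the matrix obtained from $B_t$ by deleting the rows and columns in $I$. We regard the empty matrix as having a reddening sequence.

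\begin{theorem}\label{local}
Assume that the elements $x_{I;t}$, for the pairs $(t,I)$ such that $B_t\setminus I$ has a reddening sequence, generate the unit ideal of $\mc{A}^\circ_\Cset$. Then $B$ has a reddening sequence.
\end{theorem}
\begin{proof}
Let $\nu\in\mc{V}(B)$. The elements of $\mc{A}^\circ_\Cset$ of positive valuation, together with $0$, form a proper ideal. So $\val_\nu(x_{I;t})=0$ for one of the given pairs, i.e., $\nu^t_i=0$ for all $i\in I$. Mutations in the directions outside $I$ then act on the other coordinates of $\nu^t$ by the rule \eqref{trop} for the matrix $B_t\setminus I$. Hence these coordinates form an element of $\mc{V}(B_t\setminus I)$, which is $\{0\}$ by Theorem \ref{main1}. Thus $\nu^t=0$, and so $\nu=0$. Theorem \ref{main1} now applies to $B$.
\end{proof}

Following Muller \cite{Mu1}, $\mc{A}^\circ$ is {\em locally acyclic} if its spectrum is covered by open sets $\{x_{I;t}\neq0\}$ such that $B_t\setminus I$ is acyclic and $\mc{A}^\circ[x_{I;t}^{-1}]$ is the cluster algebra obtained by freezing $I$.

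\begin{corollary}
Every locally acyclic cluster algebra of geometric type has a reddening sequence.
\end{corollary}
\begin{proof}
An acyclic matrix has a reddening sequence. This is well known, and it also follows from Theorem \ref{main1}. Indeed, the support of a nonzero vector $\nu\in\Rset^n_{\geq0}$ contains an index $k$ such that $b_{ik}\leq0$ for all $i$ in the support, and then $\nu'_k=-\nu_k<0$. Now apply Theorem \ref{local}.
\end{proof}

\subsection{Rational singularities}
Locally acyclic cluster algebras have canonical singularities \cite{BMRS}. The next result shows that mild singularities already force the existence of a reddening sequence, with no assumption on a covering.

\begin{theorem}\label{rational}
Assume that $\mc{A}^\circ_\Cset=\mc{U}$, that this algebra is finitely generated, and that $X:=\Spec\mc{U}$ has rational singularities. Then $B$ has a reddening sequence.
\end{theorem}
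\begin{proof}
The open subsets $\{x_{1;t}\cdots x_{n;t}\neq0\}$ of the normal affine variety $X$ are tori. Their union has the same regular functions as $X$, so its complement has codimension at least $2$. The form
\[
\omega:=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_m}{x_m}
\]
changes only by a sign under mutation. So it is regular on all of these tori, and is a section of the canonical sheaf $\omega_X$. Since $X$ has rational singularities, $\omega$ is regular on every resolution of $X$ \cite[\S 5.1]{KM}.

The algebra $\mc{U}$ is generated by finitely many cluster variables and the inverses of the frozen ones. So $\mc{V}(B)$ is a rational polyhedral cone, cut out by the exponents of the Laurent monomials of these cluster variables. Suppose that it is nonzero, and let $\nu$ be a primitive integer vector in it. Then $\val_\nu$ is the order of vanishing along a toric divisor, and $\omega$ has a simple pole along this divisor. As $\val_\nu\geq0$ on $\mc{U}$, the divisor appears on some resolution of $X$. This is a contradiction. Hence $\mc{V}(B)=\{0\}$, and Theorem \ref{main1} applies.
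\end{proof}

\subsection{The Fock--Goncharov conjecture}
Take principal coefficients. The {\em full Fock--Goncharov conjecture}, in the form of \cite{GHKK}, asserts that the theta functions $\vartheta_g$ for all $g\in\Zset^{2n}$ are Laurent polynomials and form a basis of $\mc{U}$. It holds when the cluster complex is large \cite[Proposition 0.14]{GHKK}. We obtain a converse.

\begin{theorem}\label{FG}
Assume that $\mc{A}$ has principal coefficients and that $\mc{A}^\circ_\Cset=\mc{U}$. Then the full Fock--Goncharov conjecture holds if and only if $B$ has a reddening sequence.
\end{theorem}
\begin{proof}
A reddening sequence gives (r2), and hence the conjecture. Conversely, assume the conjecture and let $\nu\in\mc{V}(B)$. For $1\leq i\leq n$, the function $\vartheta_{-e_i}$ lies in $\mc{U}=\mc{A}^\circ_\Cset$ and contains the monomial $x_i^{-1}$. Therefore $0\leq\val_\nu(\vartheta_{-e_i})\leq-\nu_i$. So $\nu=0$, and Theorem \ref{main1} applies.
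\end{proof}

We do not know whether the equality $\mc{A}^\circ_\Cset=\mc{U}$ by itself implies the existence of a reddening sequence. By Theorems \ref{rational} and \ref{FG}, a finitely generated counterexample with principal coefficients would have a non-rational singularity and would violate the full Fock--Goncharov conjecture.

\begin{thebibliography}{99}

\bibitem{Ba} A. Barvinok, {\em A course in convexity}, Grad. Stud. Math. 54, Amer. Math. Soc., 2002.

\bibitem{BMRS} A. Benito, G. Muller, J. Rajchgot, and K. E. Smith, {\em Singularities of locally acyclic cluster algebras}, Algebra Number Theory {\bf 9} (2015), 913--936.

\bibitem{BZ} A. Berenstein and A. Zelevinsky, {\em Quantum cluster algebras}, Adv. Math. {\bf 195} (2005), 405--455.

\bibitem{Br} T. Bridgeland, {\em Scattering diagrams, Hall algebras and stability conditions}, Algebr. Geom. {\bf 4} (2017), 523--561.

\bibitem{BM} E. Bucher and J. Machacek, {\em Reddening sequences for Banff quivers and the class $\mc{P}$}, SIGMA {\bf 16} (2020), Paper 049.

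\bibitem{CL} P. Cao and F. Li, {\em Uniform column sign-coherence and the existence of maximal green sequences}, J. Algebraic Combin. {\bf 50} (2019), 403--417.

\bibitem{CGGLSS} R. Casals, E. Gorsky, M. Gorsky, I. Le, L. Shen, and J. Simental, {\em Cluster structures on braid varieties}, J. Amer. Math. Soc. {\bf 38} (2025), 369--479.

\bibitem{DK} L. Demonet and B. Keller, {\em A survey on maximal green sequences}, Contemp. Math. {\bf 758} (2020), 267--286.

\bibitem{FZ} S. Fomin and A. Zelevinsky, {\em Cluster algebras IV: Coefficients}, Compos. Math. {\bf 143} (2007), 112--164.

\bibitem{GLL} K. R. Goodearl, S. Launois, and T. H. Lenagan, {\em Torus-invariant prime ideals in quantum matrices, totally nonnegative cells and symplectic leaves}, Math. Z. {\bf 269} (2011), 29--45.

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel, and M. Kontsevich, {\em Canonical bases for cluster algebras}, J. Amer. Math. Soc. {\bf 31} (2018), 497--608.

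\bibitem{HL} D. Hernandez and B. Leclerc, {\em Cluster algebras and quantum affine algebras}, Duke Math. J. {\bf 154} (2010), 265--341.

\bibitem{KKKO} S.-J. Kang, M. Kashiwara, M. Kim, and S.-j. Oh, {\em Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. {\bf 31} (2018), 349--426.

\bibitem{KK} M. Kashiwara and M. Kim, {\em Laurent phenomenon and simple modules of quiver Hecke algebras}, Compos. Math. {\bf 155} (2019), 2263--2295.

\bibitem{KS} M. Kashiwara and P. Schapira, {\em Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{Ke} B. Keller, {\em On cluster theory and quantum dilogarithm identities}, in: Representations of algebras and related topics, Eur. Math. Soc., 2011, 85--116.

\bibitem{KiSt} D. Kinderlehrer and G. Stampacchia, {\em An introduction to variational inequalities and their applications}, Academic Press, 1980.

\bibitem{KM} J. Koll\'ar and S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

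\bibitem{La} S. Ladkani, {\em On cluster algebras from once punctured closed surfaces}, arXiv:1310.4454.

\bibitem{Mi} M. R. Mills, {\em On the relationship between green-to-red sequences, local-acyclicity, and upper cluster algebras}, preprint, 2018.

\bibitem{Mu1} G. Muller, {\em Locally acyclic cluster algebras}, Adv. Math. {\bf 233} (2013), 207--247.

\bibitem{Mu2} G. Muller, {\em The existence of a maximal green sequence is not invariant under quiver mutation}, Electron. J. Combin. {\bf 23} (2016), Paper 2.47.

\bibitem{NZ} T. Nakanishi and A. Zelevinsky, {\em On tropical dualities in cluster algebras}, Contemp. Math. {\bf 565} (2012), 217--226.

\bibitem{Q} F. Qin, {\em Bases for upper cluster algebras and tropical points}, J. Eur. Math. Soc. {\bf 26} (2024), 1255--1312.

\bibitem{Se} A. I. Seven, {\em Maximal green sequences of skew-symmetrizable $3\times3$ matrices}, Linear Algebra Appl. {\bf 440} (2014), 125--130.

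\bibitem{VY} K. Vashaw and M. Yakimov, {\em Prime spectra of abelian 2-categories and categorifications of Richardson varieties}, arXiv:1802.00488.

\bibitem{Ya} M. Yakimov, {\em Maximal green sequences for quantum and Poisson CGL extensions}, arXiv:2603.14376.

\bibitem{Yu} T. Yurikusa, {\em Density of $g$-vector cones from triangulated surfaces}, Int. Math. Res. Not. IMRN (2020), no. 21, 8081--8119.

\end{thebibliography}
\end{document}
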